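# List Decoding up to Capacity in Quasilinear Time and Polylogarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fathollahi, Ron-Zewi and Wootters constructed rate-$R$ codes over a constant alphabet that can be deterministically list decoded from a $1-R-\tau$ fraction of errors in time $N^{1+\tau}$ and space $N^\tau$, with a large constant list size. We obtain the same rate and radius over a constant alphabet with time $N\operatorname{polylog}N$, space $\operatorname{polylog}N$, and list size $\lfloor(1-R)/\tau\rfloor$. This list size is within one of the best possible. The time and space bounds also hold for list recovery.

## 1. Introduction

Write $\Delta$ for relative Hamming distance. For a sequence of lists $\mathcal S=(S_1,\dots,S_N)$, let $\Delta(c,\mathcal S)$ be the fraction of $i$ with $c_i\notin S_i$. A code is *$(\rho,\ell,L)$-list recoverable* if, whenever all $|S_i|\le\ell$, at most $L$ codewords have $\Delta(c,\mathcal S)\le\rho$. List decoding is the case $\ell=1$. An *additive* code is an $\mathbb F_2$-subspace of $\Sigma^N$, where $\Sigma=\mathbb F_2^b$. It is *explicit* if a generator matrix can be computed in deterministic polynomial time.

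We use the model of [CM25, FRW]. A decoder is a uniform algorithm with random access to a read-only input and to its work memory. It prints codewords, in order, on a write-only tape. Only work memory counts as space.

### Previous results

Cook and Moshkovitz gave asymptotically good codes with deterministic unique decoding in time $N^{1+o(1)}$ and space $N^{o(1)}$ [CM25]. They then gave list decoders with time $N^{1+\tau}$ and space $N^\tau$, at rates far below capacity [CM26].

Fathollahi, Ron-Zewi and Wootters [FRW] reached capacity with time $N^{1+\tau}$ and space $N^\tau$. This is the best previous result we know for the problem. Their list-size bound is multiply exponential in $1/\tau$. They suggest that their method could give space $N^{o(1)}$ at the cost of a growing list size.

Without a space bound, quasilinear-time decoding up to capacity is known deterministically over polynomial-size alphabets [AHS], and with randomness over constant alphabets [ST25]. Explicit constant-alphabet codes with optimal list size are given in [JMST]. Dikstein, Hopkins, Impagliazzo and Pitassi [DHIP] obtained randomized *approximate* local list decoding with polylogarithmically many queries, at a small constant rate.

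### New results

**Theorem 1.** There is an absolute constant $c_0$ with the following property. Fix $R\in(0,1)$, $0<\varepsilon<1-R$, and integers $\ell,k\ge1$. For every sufficiently large $N$ there is an explicit additive code $C\subseteq\Sigma^N$, of rate at least $R$ and with $|\Sigma|=O(1)$, such that:

**(a)** Given lists $\mathcal S$ of size at most $\ell$, a deterministic algorithm prints exactly the codewords with $\Delta(c,\mathcal S)\le1-R-\varepsilon$. There are $O(1)$ of them. The algorithm uses time $O(N\log^{c_0}N)$ and space $O(\log^{c_0}N)$.

**(b)** For $1\le L\le k$, every word $y$ and all distinct $c^0,\dots,c^L\in C$ satisfy
$$\sum_{i=0}^L\Delta(y,c^i)>L(1-R-\varepsilon).$$

**Corollary 2.** Fix $R\in(0,1)$ and $0<\tau<1-R$. For all large $N$ there are explicit constant-alphabet codes of rate at least $R$ that can be deterministically list decoded up to radius $1-R-\tau$, with list size $\lfloor(1-R)/\tau\rfloor$, in time $N\operatorname{polylog}N$ and space $\operatorname{polylog}N$.

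*Proof.* Take $k=L=\lfloor(1-R)/\tau\rfloor$ and $\varepsilon=\tau-\frac{1-R}{L+1}\in(0,\tau)$. Then $L(1-R-\varepsilon)\ge(L+1)(1-R-\tau)$, so (b) bounds the list size. Run the algorithm in (a) twice: once to compute the distances, and once to print the codewords within the radius. ∎

The generalized Singleton bound [ShT] requires $L+1\ge(1-R)/\tau$ for any such family, so this list size is within one of optimal.

| | Time | Space | List size | Block lengths |
|---|---|---|---|---|
| [FRW] | $N^{1+\tau}$ | $N^\tau$ | $O_\tau(1)$ | infinitely many |
| This paper | $N\operatorname{polylog}N$ | $\operatorname{polylog}N$ | $\lfloor(1-R)/\tau\rfloor$ | all large $N$ |

To our knowledge, these time and space bounds are new even for unique decoding of asymptotically good codes. The exponent $c_0$ is large, and we do not optimize it. As in [FRW], we claim only polynomial time for encoding.

### Method and credit

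As in [FRW], we intersect an approximately list-recoverable code of high rate with a uniquely decodable one, and then apply the transformation of Alon, Edmonds and Luby [AEL]. We replace both components.

*Approximate recovery (Section 4).* We put a high-rate Tanner code on a coset complex of the kind studied in [KO, GV]. Propagating a local guess along explicit routes in such a complex is an idea of [DHIP]. We make it work at rate near one by combining it with the equivalence classes of Hemenway and Wootters [HW]. To find good starting points deterministically, we adapt merge-and-reduce [Mat] and greedy kernel halving [KL].

*Exact correction (Section 5).* Good locally correctable codes with polylogarithmic query complexity are not known. However, we need only the *average* cost of a symbol to be polylogarithmic. We first turn errors into erasures by derandomizing the nested tests of Kumar and Mon [KM] and Cohen and Yankovitz [CY]. We then fill in the erasures recursively. In each round the budget per erased symbol doubles and the bound on the number of erasures halves. Choosing short seeds by passes over the input follows [CM25].

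## 2. Conventions and tools

Fixed parameters may affect hidden constants and the meaning of "large". All exponents in $\operatorname{poly}(\cdot)$ are absolute. Norms refer to the uniform probability measure. In Sections 3–5, $n=2^m$ with $m$ large, and $\Sigma=\mathbb F_2^b$.

An algorithm on inputs of length $n$ is **efficient** if it is deterministic and uses time $n\operatorname{polylog}n$ and space $\operatorname{polylog}n$.

A *description* of a word, or of a sequence of lists, is a string of $\operatorname{polylog}n$ bits. From it, a fixed deterministic algorithm with access to the input computes entry $j$ in space $\operatorname{polylog}n$ and some time $t_j$. The description is

- **local** if every $t_j\le\operatorname{polylog}n$;
- **amortized** if $\sum_jt_j\le n\operatorname{polylog}n$.

If the input to an algorithm is supplied by a local description, then efficiency is preserved, and so are both properties of the descriptions it outputs. We compose in this way only a bounded number of times.

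We use five known results.

**F1 (small-bias sets [AGHP]).** In time $\operatorname{poly}(r,2^a)$ one can construct a multiset $S\subseteq\mathbb F_2^r$ of size $4^a$ on which every nontrivial character has mean at most $r/2^a$ in absolute value. Hence $F\mapsto\mathbb E_{\sigma\in S}F(\cdot+\sigma)$ has norm at most $r/2^a$ on mean-zero functions.

**F2 (unbalanced expanders [GUV], with their $\alpha=1/2$).** For $K\le M$ and $\xi\in(0,1)$ there are $D_1=O((\xi^{-1}\log^2M)^3)$ maps $h_y:[M]\to[M_1]$, with $M_1\le D_1^2K^{3/2}$, such that $\mathbb E_y|h_y(E)|\ge(1-\xi)|E|$ whenever $|E|\le K$. They are computable in time $\operatorname{poly}(M,1/\xi)$.

**F3 (folded Reed–Solomon codes [GW]).** For fixed $\ell,\xi$ there are constants $s,r$ such that the following holds when $|\mathbb F|>sd$. The $s$-folded Reed–Solomon code in $(\mathbb F^s)^d$ of rate $1-\xi$ has distance at least $\xi$. Given lists of size $\ell$, one can find an affine subspace of the code, of dimension at most $r$, that contains every codeword within distance $\xi/2$ of the lists. This takes deterministic time $\operatorname{poly}(d,|\mathbb F|)$.

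**F4 (random linear codes [AGGLZ, Theorem 1.3]).** Let $Q\ge2^{10L/\xi}$. With probability tending to one as $d\to\infty$, a random linear code of rate $R$ in $\mathbb F_Q^d$ satisfies $\sum_{i=0}^L\Delta(y,c^i)\ge L(1-R-\xi)$ for all $y$ and all distinct codewords $c^0,\dots,c^L$.

**F5 (samplers).** Fix $\xi,\nu>0$ and a sufficiently large power $d$ of $8$. For all large $N$ there are permutations $\pi_1,\dots,\pi_d$ of $[N]$, computable and invertible in time $\operatorname{polylog}N$, with the following property. For every $F:[N]\to[0,1]$, all but $\nu N$ points $u$ satisfy $|\mathbb E_iF(\pi_i(u))-\mathbb EF|\le\xi$.

To obtain F5, take a power of the Margulis–Gabber–Galil expander on $\lfloor\sqrt N\rfloor^2$ points [HLW, Section 8], fix the other $o(N)$ points, and apply Chebyshev's inequality.

We also need inner codes. The next two lemmas are standard in substance; compare [KRSW] and [FRW, Theorem 6.2].

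**Lemma 3.** Let $\Sigma$ be a vector space over a finite field $\mathbb F$, with $|\Sigma|\ge(2\ell)^{2/\xi}$, and let $R+\xi<1$. Take a random $\mathbb F$-linear map from a space of size $|\Sigma|^{Rd}$ to $\Sigma^d$. With probability $1-o(1)$ it is injective, and its image has distance at least $1-R-\xi$ and is $(1-R-\xi,\ell,|\mathbb F|^{2\ell/\xi})$-list recoverable.

*Proof.* A uniform word agrees with given lists in at least $(R+\xi)d$ places with probability at most
$$(2\ell)^d|\Sigma|^{-(R+\xi)d}\le|\Sigma|^{-(R+\xi/2)d}.$$
Using the lists $\{0\}$ and a union bound gives injectivity and distance.

Linearly independent messages have independent images. So the probability that some $r$ independent messages all have images close to a common sequence of lists is at most $|\Sigma|^{\ell d-r\xi d/2}$. This is $o(1)$ when $r>2\ell/\xi$. ∎

**Lemma 4.** Fix $\ell,\zeta$. There are $\rho>0$, $L$ and $b_0$ such that the following holds for every fixed $b\ge b_0$ and all large $d$. In deterministic time $\operatorname{poly}(d)$ one can construct, and $(\rho,\ell,L)$-list recover, an additive code in $(\mathbb F_2^b)^d$ of rate at least $1-\zeta$ and distance greater than $2\rho$.

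*Proof.* Consider the affine space $V$ in F3. As long as fewer than $\xi d$ coordinates have been used, the unused coordinates determine a codeword. Hence at most $r$ of them determine an element of $V$. We can therefore greedily find at least $\xi d/r$ disjoint determining sets, each of size at most $r$.

Each such set yields at most $\ell^r$ elements of $V$ consistent with its lists. A codeword within distance $\xi/(2r)$ of the lists is yielded by at least half the sets. So folded Reed–Solomon codes are $(\xi/(2r),\ell,2\ell^r)$-list recoverable in polynomial time.

Put $\xi=\zeta/5$ and concatenate three codes:

1. a folded Reed–Solomon code in characteristic two, with $O(\log d)$-bit symbols;
2. another such code, with $O(\log\log d)$-bit symbols;
3. a code from Lemma 3 with $\mathbb F=\mathbb F_2$ and rate $1-2\xi$, found by exhaustive search in time $2^{O((\log\log d)^2)}$.

Choose the parameters from the inside out, so that each output list size is the next input list size. Rates, distances and recovery radii multiply, and none of these constants depends on $b$. Rounding and padding with zeros to length $d$ lose $o(1)$. Finally, decrease $\rho$ below half the distance. ∎

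## 3. Reducing the error to inverse polylogarithmic

**Proposition 5.** Fix $\ell,\zeta$. There are $\rho>0$, $L$ and $b_0$ such that the following holds for fixed $b\ge b_0$ and any $\eta=1/\operatorname{poly}(m)$. There is an explicit additive code $C_1\subseteq\Sigma^n$ of rate at least $1-2\zeta$ with two properties.

**(a)** Given lists $\mathcal S$ of size $\ell$, one obtains a local description of lists $\mathcal S'$ of size at most $L$ such that, for all $c\in C_1$,
$$\Delta(c,\mathcal S)\le\rho\quad\Longrightarrow\quad\Delta(c,\mathcal S')\le\eta.$$

**(b)** The same holds with words in place of both $\mathcal S$ and $\mathcal S'$.

*Proof.* Take codes $I_1,I_2$ from Lemma 4 with parameters $(\rho_1,\ell,L_1)$ and $(\rho_2,L_1,L)$. Put $\rho=\rho_1\rho_2/2$. Let $a$ be least such that $\lambda=m/2^a$ satisfies $4\lambda^2/\rho_2^2\le\eta$. Then $4^a=\operatorname{poly}(m)$.

Identify the positions with $\mathbb F_2^{m-2a}\times S$, with $S$ from F1. Require every left block $\{(g,\sigma):\sigma\in S\}$ to carry a word of $I_1$, and every right block $\{(g+\sigma,\sigma):\sigma\in S\}$ to carry a word of $I_2$. Counting constraints gives the rate.

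List recover the left blocks and project their lists to the positions. Then do the same for the right blocks. Each final list is computable in time $\operatorname{poly}(m)$.

If $\Delta(c,\mathcal S)\le\rho$, at most a $\rho_2/2$ fraction of the left blocks lose $c$. By F1 and Chebyshev's inequality, at most a $4\lambda^2/\rho_2^2$ fraction of the right blocks have more than a $\rho_2$ fraction of their positions in those left blocks. All other right blocks retain $c$. This proves (a). For (b), use unique decoding in both steps. ∎

## 4. Approximate list recovery

**Proposition 6.** Fix $\ell,\zeta$ and $\epsilon\in(0,1)$. For every sufficiently large fixed $b$ there are a constant $\kappa>0$ and an explicit additive code $C_2\subseteq\Sigma^n$ of rate at least $1-2\zeta$ with the following property.

Given lists $\mathcal S$ of size $\ell$, an efficient algorithm outputs a nonempty sequence of $\operatorname{poly}(m)$ local descriptions of words. Every $c\in C_2$ with $\Delta(c,\mathcal S)\le m^{-600}$ is within distance $4\epsilon$ of at least a $\kappa$ fraction of these words.

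In this section we call such a codeword $c$ *close*.

### 4.1 The group

Let $q$ be the power of two in $[m^{20},2m^{20})$. Let $h$ be the largest integer with $q^{15h-11}\le n$, and put $t=n/q^{15h-11}$. Then $2\le h\le m$ and $t<q^{15}$.

Let $G$ be the group of $4\times4$ matrices over $\mathbb F_q[T]/(T^h)$ that have determinant one and are upper unitriangular modulo $T$. The determinant condition determines $g_{44}$ from the other entries, so $|G|=q^{15h-9}\le q^2n$.

Write $e_{ij}(x)=I+xE_{ij}$, and set
$$X_1=e_{12}(\mathbb F_q),\quad X_2=e_{23}(\mathbb F_q),\quad X_3=e_{34}(\mathbb F_q),\quad X_4=e_{41}(T\mathbb F_q).$$
The group $X_1$ commutes with $X_3$, and $X_2$ commutes with $X_4$. With indices modulo four, define
$$U=X_1X_3,\qquad W=X_2X_4,\qquad H_i=\langle X_{i-1},X_i,X_{i+1}\rangle.$$

Each $H_i$ is isomorphic to the unitriangular group $\mathrm{UT}_4(\mathbb F_q)$, of order $q^6$, with its three generating groups on the superdiagonal. To see this, reorder the matrix indices cyclically and drop the factors $T$. Note that $W\le H_1,H_3$ and $U\le H_2,H_4$. All cosets below are left cosets.

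**Lemma 7 (routing).** There is a chain $1=G_0<G_1<\dots<G_s=G$, with $s\le2m$, and elements $\gamma_j$ such that $G_j=G_{j-1}\sqcup G_{j-1}\gamma_j$. Each $\gamma_j$ is a product of $O(m^3)$ elements of $X_1\cup\dots\cup X_4$. These products are computable in time $\operatorname{poly}(m)$. So is the unique expression $g=\gamma_1^{b_1}\cdots\gamma_s^{b_s}$, with $b_j\in\{0,1\}$, of a given $g\in G$.

*Proof.* Filter $G$ first by the three superdiagonals modulo $T$, and then by the congruence subgroups $\{g\equiv I\bmod T^e\}$. Every factor is an $\mathbb F_2$-vector space. Each congruence factor is the additive group of trace-zero matrices.

Each factor has a basis represented by matrices of two kinds: elementary matrices $e_{ik}(\alpha T^e)$, and diagonal matrices with adjacent entries $u,u^{-1}$, where $u=1+\alpha T^e$. List these representatives as $\gamma_1,\dots,\gamma_s$, deepest factor first, and let $G_j=\langle\gamma_1,\dots,\gamma_j\rangle$. The bits $b_j$ are found by linear algebra, one factor at a time, starting from the top.

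Give $e_{ik}(\alpha T^e)\in G$ the weight $w=4e+k-i$. It is positive and not divisible by four. Elements of weight one are generators.

If $w\ge2$, write $w=w_1+w_2$, where both parts are positive, at most $(w+3)/2$, and not divisible by four. For $w=2,3$ this is immediate. For $w\ge5$, one of $w_1=\lfloor w/2\rfloor-1,\lfloor w/2\rfloor,\lfloor w/2\rfloor+1$ works, because only two residues are forbidden. Taking $j\equiv i+w_1\pmod4$ gives the commutator identity
$$e_{ik}(\alpha T^e)=[e_{ij}(\alpha T^{e_1}),\,e_{jk}(T^{e_2})],$$
where $e_1,e_2\ge0$ and the two factors have weights $w_1,w_2$. The recursion has depth $\log_2w+O(1)$, so it gives a word of length $O(h^2)$.

Consequently every elementary matrix in $G$ has a word of length $O(h^3)$. For the diagonal representatives, use the following identity in the two relevant coordinates, with $u=1+x$:
$$\operatorname{diag}(u,u^{-1})=e_{21}(-x/u)\,e_{12}(1)\,e_{21}(x)\,e_{12}(-1/u).\qquad∎$$

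For a subgroup $Y$, let $\mathsf M_YF(g)=\mathbb E_{y\in Y}F(gy)$. This is an orthogonal projection.

**Lemma 8 (local expansion).** Let $Y_1,Y_2,Y_3$ be the superdiagonal subgroups of $\mathrm{UT}_4(\mathbb F_q)$, and let $\mu$ be the uniform measure. Put $P=\langle Y_1,Y_2\rangle$ and $P'=\langle Y_2,Y_3\rangle$.

**(a)** If $E$ is a union of $P$-cosets and $E'$ is a union of $P'$-cosets, then
$$\mu(E\cap E')\le\mu(E)\mu(E')+q^{-1/2}\sqrt{\mu(E)\mu(E')}.$$

**(b)** If $F$ has mean zero and is constant on $Y_2$-cosets, then $\|\mathsf M_{Y_1Y_3}F\|\le2q^{-1/2}\|F\|$.

*Proof.* A function $F$ constant on $P$-cosets depends only on $(g_{14},g_{24},g_{34})\in\mathbb F_q^3$. Right multiplication by $e_{34}(y)$ adds $y(g_{13},g_{23},1)$ to this vector. If $F$ has mean zero, Fourier expansion gives
$$\|\mathsf M_{Y_3}F\|^2=\sum_{\chi\ne0}|\widehat F(\chi)|^2\Pr_{\alpha,\beta}[\chi\cdot(\alpha,\beta,1)=0]\le\|F\|^2/q.\tag{1}$$
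Since $\mu(E\cap E')=\langle\mathsf M_{Y_3}1_E,1_{E'}\rangle$, this proves (a).

The same computation in $P\cong\mathrm{UT}_3(\mathbb F_q)$, applied on each $P$-coset, gives $\|\mathsf M_{Y_2}\mathsf M_{Y_1}-\mathsf M_P\|\le q^{-1/2}$. Take adjoints. For $F$ as in (b), using (1) in the last step,
$$\|\mathsf M_{Y_1Y_3}F\|=\|\mathsf M_{Y_3}\mathsf M_{Y_1}\mathsf M_{Y_2}F\|\le\|\mathsf M_{Y_3}\mathsf M_PF\|+q^{-1/2}\|F\|\le2q^{-1/2}\|F\|.\qquad∎$$

### 4.2 The code and its components

Every coset of $W$ has a unique representative in which the constant coefficient of $g_{23}$ and the $T$-coefficient of $g_{41}$ vanish. This gives a bijection between the $n$ positions and $(G/W)\times[t]$, computable in both directions in time $\operatorname{poly}(m)$. We therefore regard a word as a function $G\to\Gamma:=\Sigma^t$ that is constant on $W$-cosets.

A **block** is a coset of $H_1$ or $H_3$. It carries $q^4t$ positions. Define $C_2$ by requiring every block to carry a word of the code from Lemma 4. Each position lies in two blocks, so the rate is at least $1-2\zeta$.

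Given $\mathcal S$, list recovery on a block $B$ gives a list $\mathcal L_B$ of at most $L=O(1)$ functions $B\to\Gamma$. If the list is empty, replace it by $\{0\}$. Call $g,g'\in B$ *equivalent in $B$* if
$$f(g)=f'(g)\iff f(g')=f'(g')\qquad\text{for all }f,f'\in\mathcal L_B.$$
There are at most $K=L^L$ classes. For equivalent $g,g'$, the rule $f(g)\mapsto f(g')$ is well defined. Extend it by zero to a map $\Gamma\to\Gamma$.

A **region** is a coset of $H_2$ or $H_4$. We apply Lemma 8 to it with $(Y_1,Y_2,Y_3)$ equal to $(X_1,X_2,X_3)$ or $(X_3,X_4,X_1)$, respectively. In both cases $Y_1Y_3=U$ and $Y_2\le W$. Moreover, every coset of $P$ or $P'$ lies in a block.

Split each coset of $P$ or $P'$ in the region into at most $K$ **pieces**, according to equivalence in its block. The **components** of the region are the connected components obtained by joining elements that share a piece. Each component is a union of $Y_2$-cosets, because $Y_2\le P\cap W$.

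For $g,g'$ in the same component, compose the maps above along a path to obtain $\phi_{g,g'}:\Gamma\to\Gamma$. A region has $q^6$ elements, so its components and these maps can be computed in time $\operatorname{poly}(m)$.

Call a region *clean for $c$* if $c|_B\in\mathcal L_B$ for every block $B$ meeting it. In a clean region,
$$\phi_{g,g'}(c(g))=c(g').\tag{2}$$
If $c$ is close, the fraction of blocks of each type that lose $c$ is at most $q^{19}m^{-600}$. A union bound over the elements of a region gives, for $i=2,4$,
$$\Pr_g[gH_i\text{ is not clean for }c]\le2q^{25}m^{-600}\le1/q.\tag{3}$$

**Lemma 9.** Let $\theta\ge2q^{-1/2}$. In any region, the components of measure less than $\theta^2/2$ have total measure at most $2K\theta$.

*Proof.* Cosets of $P$ and $P'$ have size $q^3$. Whenever a piece has at least one but fewer than $\theta q^3$ remaining elements, delete those elements. Each piece triggers at most one deletion, so the deleted measure is at most $2K\theta$.

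Suppose a component has a nonempty surviving part $Z$. Let $E$ and $E'$ be the unions of the $P$-cosets and the $P'$-cosets meeting $Z$. Each of these cosets contains at least $\theta q^3$ elements of $Z$. With $x=\sqrt{\mu(E)\mu(E')}$, Lemma 8(a) gives
$$\theta x\le\mu(Z)\le x^2+q^{-1/2}x.$$
Hence $x\ge\theta/2$ and $\mu(Z)\ge\theta^2/2$. ∎

### 4.3 Guessing and transporting views

A **view** is an element of $\Gamma^U$, with relative Hamming distance over the alphabet $\Gamma$. The view of $c$ at $g$ is $c_g=(c(gu))_{u\in U}$. A map on views is *nonexpanding* if it does not increase distances.

**Lemma 10.** There is a constant $A$ with the following property. For each $g\in G$, one can compute from $\mathcal S$, in time $\operatorname{poly}(m)$, a multiset $\mathcal A_g$ of $A$ views and nonexpanding maps $\tau_{g,1},\dots,\tau_{g,s}$. For every close $c$ and every $j$ they satisfy
$$\mathbb E_g\min_{v\in\mathcal A_g}\Delta(v,c_g)\le\epsilon,\qquad\mathbb E_g\,\Delta(\tau_{g,j}(c_g),c_{g\gamma_j})=O(m^{-2}).$$

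*Proof.* *Guessing.* Put $\theta=\epsilon/(4K)$. The region $gH_2$ has at most $2/\theta^2$ components of measure at least $\theta^2/2$. In each, choose one element, guess its value among the at most $L$ values offered by its $H_1$-block, and propagate the guess using $\phi$. Assign zero elsewhere and restrict to $gU$. Let $\mathcal A_g$ consist of all resulting views, padded to a constant size $A$.

In a clean region, one guess is correct on all these components, by (2). For each $u\in U$, the element $gu$ is uniform in the region when $g$ is. Lemma 9 and (3) therefore bound the expected error by $2K\theta+1/q\le\epsilon$.

*One step of transport.* We construct a map from views at $g$ to views at $gy$, for a generator $y$. If $y\in X_1\cup X_3$, then $c_{gy}(u)=c_g(yu)$, so a permutation of coordinates is exact.

If $y\in X_2\cup X_4$, then $gU$ and $gyU$ lie in a common region, namely $gH_2$ or $gH_4$. Choose a permutation $\pi$ of $U$ so that $g\pi(u)$ and $gyu$ lie in the same component for as many $u$ as possible. Map a view $v$ to the view whose entry at $u$ is
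$$\phi_{g\pi(u),\,gyu}(v_{\pi(u)})$$
for these matched $u$, and zero for the others. This map is nonexpanding because $\pi$ is a permutation. In a clean region it transports $c_g$ correctly at every matched $u$.

For a component $Z$, let $\mu_g(Z)=|Z\cap gU|/|U|=\mathsf M_U1_Z(g)$. The unmatched fraction is $\frac12\sum_Z|\mu_g(Z)-\mu_{gy}(Z)|$. By Lemma 8(b), its average over $g$ in the region is at most
$$\sum_Z\mathbb E_g|\mu_g(Z)-\mu(Z)|\le\sum_Z\min\Bigl\{2\mu(Z),\ 2q^{-1/2}\sqrt{\mu(Z)}\Bigr\}.$$

Apply Lemma 9, now with $\theta=q^{-1/4}$. The small components contribute at most $4K\theta$. There are at most $2/\theta^2$ others, and by Cauchy–Schwarz they contribute at most $2\sqrt2\,q^{-1/2}/\theta$. Together with (3), the expected error of one step is $O(q^{-1/4})=O(m^{-5})$.

*Composition.* Define $\tau_{g,j}$ by composing these maps along the word for $\gamma_j$ from Lemma 7. For uniform $g$, every intermediate element is uniform. Since the maps are nonexpanding, the errors of the $O(m^3)$ steps at most add. ∎

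### 4.4 Choosing starting points deterministically

A **candidate** is a pair $(z,v)$ with $z\in G$ and $v\in\mathcal A_z$. It defines a function $f:G\to\Gamma^U$ by
$$f(z)=v,\qquad f(g\gamma_j)=\tau_{g,j}(f(g))\quad\text{for }g\in zG_{j-1}.$$
By Lemma 7, any value of $f$ is computable in time $\operatorname{poly}(m)$.

We cannot afford to evaluate every candidate on all of $G$. Instead we repeatedly discard half of the candidates, while doubling the set on which the others are evaluated.

For $B\subseteq G$, define the agreement
$$a_B(f,f')=\Pr_{g\in B,\,u\in U}[f(g)_u=f'(g)_u].$$
We identify a codeword $c$ with the function $g\mapsto c_g$. Fix an integer $r$ with $(1-\epsilon)^r\le1/(4A)$.

There are unit vectors $\psi_B(f)$ with
$$\langle\psi_B(f),\psi_B(f')\rangle=a_B(f,f')^r.$$
Namely, take the $r$-th tensor power of the normalized indicator of $\{(g,u,f(g)_u):g\in B,u\in U\}$. The algorithm uses only the inner products of these vectors.

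**The algorithm.** Put $J=Am^4$. For each coset $B$ of each $G_j$, we form a multiset $\mathcal F_B$ of $J$ candidates that start in $B$. For $B=\{z\}$, take $m^4$ copies of each $(z,v)$ with $v\in\mathcal A_z$.

Otherwise, split $B$ into two cosets $B_0,B_1$ of $G_{j-1}$. Recursively obtain $\mathcal F_{B_0}=(f_i)_{i\le J}$ and $\mathcal F_{B_1}=(f'_i)_{i\le J}$. Put $x_i=\psi_B(f_i)-\psi_B(f'_i)$. Choose signs $\sigma_i\in\{\pm1\}$ in order, so that
$$\Bigl\langle\sigma_ix_i,\sum_{i'<i}\sigma_{i'}x_{i'}\Bigr\rangle\le0.$$
Keep $f_i$ if $\sigma_i=1$, and keep $f'_i$ otherwise.

**Resources.** The $O(J^2)$ inner products at $B$ can be computed exactly in time $|B|\operatorname{poly}(m)$ and space $\operatorname{poly}(m)$. The cosets at each level partition $G$, so the total time is $s|G|\operatorname{poly}(m)$. A depth-first traversal stores $O(sJ)$ candidates. Thus the algorithm is efficient.

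**Analysis.** Fix a close $c$, and put
$$\Phi(B)=\mathbb E_{f\in\mathcal F_B}\,a_B(f,c)^r,\qquad\operatorname{err}_j(g)=\Delta(\tau_{g,j}(c_g),c_{g\gamma_j}).$$

If $f$ starts in $B_0$, then $B_1=B_0\gamma_j$. For $g\in B_0$, nonexpansion gives
$$\Delta(f(g\gamma_j),c_{g\gamma_j})\le\Delta(f(g),c_g)+\operatorname{err}_j(g).$$
Hence $a_B(f,c)\ge a_{B_0}(f,c)-\mathbb E_{g\in B}\operatorname{err}_j(g)$. The symmetric statement holds for $B_1$.

The choice of signs ensures $\|\sum_i\sigma_ix_i\|^2\le\sum_i\|x_i\|^2\le4J$. The mean of the retained vectors differs from the mean of all $2J$ vectors by $\frac1{2J}\sum_i\sigma_ix_i$, which has norm at most $J^{-1/2}$. Taking inner products with $\psi_B(c)$ gives
$$\Phi(B)\ge\frac{\Phi(B_0)+\Phi(B_1)}2-r\,\mathbb E_{g\in B}\operatorname{err}_j(g)-J^{-1/2}.\tag{4}$$

Put $p=(1-\epsilon)^r/A$, a positive constant. Lemma 10 and Jensen's inequality give $\mathbb E_z\Phi(\{z\})\ge p$. Average (4) over each level and sum over the $s\le2m$ levels:
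$$\Phi(G)\ge p-O(1/m)\ge p/2.$$
Candidates with agreement below $(1-\epsilon)^2$ contribute at most $(1-\epsilon)^{2r}\le p/4$. So at least a $p/4$ fraction of $\mathcal F_G$ has agreement at least $1-2\epsilon$ with $c$.

Finally, for each $f\in\mathcal F_G$, $u\in U$ and $w\in W$, output a description of the word
$$gW\longmapsto f(gwu^{-1})_u,$$
where $g$ is the chosen representative of its coset. These descriptions are local. Since $(c_{gwu^{-1}})_u=c(g)$, the average over $(u,w)$ of the distance from this word to $c$ is at most $1-a_G(f,c)$. Markov's inequality proves Proposition 6 with $\kappa=p/8$. ∎

## 5. Exact correction

**Proposition 11.** There is $\eta_0=1/\operatorname{poly}(m)$ such that, for every fixed $b$, there is an explicit additive code $C_3\subseteq\Sigma^n$ of rate at least $1-1/m$ with the following property. Given a word $y$, an efficient algorithm either fails or outputs an amortized description of a word. If $c\in C_3$ and $\Delta(y,c)\le\eta_0$, it outputs a description of $c$.

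### 5.1 The parity checks

An element of a set $E$ is *isolated* by a partition if its part contains no other element of $E$. The next lemma is a polylogarithmic-degree version of the lossless expanders of [Gol, CRT].

**Lemma 12.** There are $D,M,1/\delta\le\operatorname{poly}(m)$, with $\delta<1$, and $i_0=O(\log m)$ such that the following holds. For every $i_0\le i\le m$ there are $D$ partitions of $\{0,1\}^i$ for which:

1. Every part has size at most $M$. The part containing a given point is computable in time $\operatorname{poly}(m)$.
2. The partitions have at most $2^i/m^2$ parts in total.
3. If $|E|\le\delta2^i$, a uniformly chosen partition leaves at most $4|E|/m^2$ elements of $E$ non-isolated, in expectation.

*Proof.* Choose $a$ with $2^a\in[m^{72},2m^{72})$. Put
$$M=4^a,\quad i_0=3a,\quad\lambda=m/2^a,\quad\theta=m^6\lambda,\quad\delta=\lambda\theta.$$
Identify the points with $\mathbb F\times S$, where $\mathbb F=\mathbb F_{2^{i-2a}}$ and $S\subseteq\mathbb F$ is the multiset from F1.

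Fix $m^2$ distinct elements $\alpha\in\mathbb F$. For each $\alpha$, divide the points $(g,\sigma)$ into *buckets* according to $g+\alpha\sigma$. Each bucket is a copy of $S$.

Apply F2 with $K=\theta M=m^72^a$ and $\xi=m^{-2}$. For large $m$ we have $D_1\le m^7$ and $M_1\le m^{25}2^{3a/2}$. The partition indexed by $(\alpha,y)$ divides each $\alpha$-bucket according to $h_y$. Item 1 is immediate. The total number of parts is at most
$$m^2D_1M_12^i/M\le m^{34}2^{-a/2}2^i\le2^i/m^2.$$

For item 3, let $\mu=|E|/2^i\le\delta$. Call a bucket *heavy* if it contains more than $\theta M$ elements of $E$. For each $\alpha$, at most a $\mu/\theta$ fraction of the buckets are heavy.

For $\alpha\ne\alpha'$, the two bucket labels of a random point are a uniform $v$ and $v+(\alpha+\alpha')\sigma$, with $\sigma$ independent of $v$. Multiplication by a nonzero field element preserves bias. So, by F1, both buckets are heavy with probability at most
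$$(\mu/\theta)^2+\lambda\mu/\theta\le2\mu/m^6.$$
Summing over pairs, at most $|E|/m^2$ points lie in two or more heavy buckets. Hence a random element of $E$ lies in a heavy bucket of a random type $\alpha$ with probability at most $2/m^2$.

In any other bucket, let $E'$ be its intersection with $E$. The map $h_y$ leaves at most $2(|E'|-|h_y(E')|)$ elements non-isolated. By F2, this is at most $2|E'|/m^2$ in expectation. ∎

For every scale $i_0\le i\le m$, divide the $n$ positions into dyadic intervals of length $2^i$. Put the partitions of Lemma 12 on each interval, and call their parts *checks*. Define $C_3$ by requiring the symbols in every check to sum to zero. There are at most $n/m$ checks, which gives the rate.

In the correctness arguments below, assume $c\in C_3$ and $\Delta(y,c)\le\eta_0\le\delta$. The resource bounds will hold for every $y$.

### 5.2 Turning errors into erasures

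A position is *flagged at scale $i$* if one of its scale-$i$ checks is violated by $y$. This can be tested in time $\operatorname{poly}(m)$. Every violated check contains an error, so at each scale the flagged fraction is at most $\nu:=DM\eta_0$.

A check containing exactly one error is violated. Lemma 12 therefore gives:

> (∗) If an interval has error density at most $\delta$, then at least half of its errors are flagged at its scale.

Call an interval *dense* if at least a $\delta/4$ fraction of its positions are flagged at its scale. For each scale we choose a small set of offsets. An interval is *rejected* if it has a flagged position at one of these offsets. We arrange that all dense intervals are rejected, but few intervals are rejected in total.

At scale $i_0$, use all offsets. The rejected fraction is at most $2^{i_0}\nu$.

At a larger scale, add offsets one at a time. Let $\mathcal H$ be the set of dense intervals not yet rejected, and stop if it is empty. Give an offset $o$ the score
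$$\Pr_{B\in\mathcal H}[B\text{ is flagged at }o]-\frac{\delta}{8\nu}\Pr_B[B\text{ is flagged at }o],$$
where the second probability is over all intervals of that scale. The mean score is at least $\delta/4-\delta/8=\delta/8$.

One pass computes the mean score of all offsets with a given prefix. Indeed, while scanning an interval, we count its flagged positions, test whether it is already rejected, and count its flagged offsets with that prefix. We then update a few global counters. Fixing the bits of $o$ one at a time, we thus find an offset with at least the mean score in $O(m)$ passes.

This offset rejects at least a $\delta/8$ fraction of $\mathcal H$. Since its score is nonnegative, it rejects at most an $8\nu/\delta$ fraction of all intervals. After $\lceil8m/\delta\rceil$ rounds, $\mathcal H$ is empty. We stop after that many rounds on every input, so the procedure is efficient.

Define $O_0(j)=\bot$ if some interval containing $j$ is rejected, and $O_0(j)=y_j$ otherwise. Given the stored offsets, $O_0$ runs in time $\operatorname{poly}(m)$. The erased fraction is at most
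$$2^{i_0}\nu+m\lceil8m/\delta\rceil\cdot8\nu/\delta.$$
Fix $\eta_0=1/\operatorname{poly}(m)$ small enough that this is at most $\delta$.

**Every non-erased value is correct.** Suppose no interval containing $j$ is rejected. The top interval has error density at most $\delta$. If an interval containing $j$ has error density at most $\delta$, then (∗) and the fact that it is not dense show that its error density is below $\delta/2$. So each of its halves has error density at most $\delta$.

By induction, the scale-$i_0$ interval containing $j$ has error density at most $\delta$. It has no flagged positions, so by (∗) it has no errors.

### 5.3 Filling the erasures with doubling budgets

We construct procedures $O_1,\dots,O_m$. The *cost* of an execution is the number of calls it makes to $O_0$. Put $\Lambda=2M$.

The procedure $O_{r+1}$ is specified by $O_r$ and one of the $D$ partitions at scale $m$. On input $j$ it acts as follows.

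1. Run $O_r(j)$. If the answer is not $\bot$, return it.
2. Otherwise run $O_r$ on the other members of the check containing $j$ in the chosen partition. Abort this step if its total cost would exceed $\Lambda2^r$.
3. If all these calls finish and return symbols, return their sum. Otherwise return $\bot$.

By induction, every answer other than $\bot$ equals $c_j$.

Let $E_r=\{j:O_r(j)=\bot\}$. These sets are decreasing, and by construction
$$\operatorname{cost}(O_r(j))\le1+\sum_{p<r:\ j\in E_p}\Lambda2^p.\tag{5}$$
In particular, if $j\notin E_p$ for some $p\le r$, then $O_r(j)$ costs at most $\Lambda2^p$. If $j\notin E_0$, it costs one.

**Lemma 13.** Let $r<m$, and suppose $|E_p|\le\delta n2^{-p}$ for all $p\le r$. Then some choice of partition gives $|E_{r+1}|\le\delta n2^{-r-1}$.

*Proof.* Choose the partition at random, and put $\beta=4/m^2$. The expected number of non-isolated elements of $E_r$ is at most $\beta\delta n2^{-r}$.

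An isolated element $j\in E_r$ remains erased only if step 2 exceeds its budget. The members of its check outside $E_0$ cost at most $M\le\Lambda2^{r-1}$ in total. So the members in $E_0\setminus E_r$ must cost more than $\Lambda2^{r-1}$ in total.

The checks of the isolated elements of $E_r$ are disjoint. Suppose a member $j'$ of one of them lies in $E_{p-1}\setminus E_p$, where $1\le p\le r$. Then $j'$ costs at most $\Lambda2^p$. Also, $j'$ is non-isolated in $E_{p-1}$, since its check contains an element of $E_r\subseteq E_{p-1}$. By Lemma 12, the expected total cost of all such members is at most
$$\sum_{p=1}^r\beta|E_{p-1}|\Lambda2^p\le2r\beta\Lambda\delta n.$$

Dividing by $\Lambda2^{r-1}$, the expected number of isolated elements that exceed their budget is at most $4r\beta\delta n2^{-r}$. Therefore, for large $m$,
$$\mathbb E|E_{r+1}|\le(4r+1)\beta\,\delta n2^{-r}\le\delta n2^{-r-1}.\qquad∎$$

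In each round, the algorithm tries all $D$ partitions, counts the resulting erasures, and keeps the best one. It fails if it ever finds $|E_r|>\delta n2^{-r}$, including at $r=0$. By Lemma 13, this does not happen when $\Delta(y,c)\le\eta_0$. If it does not fail, then $|E_m|\le\delta<1$, so $O_m$ has no erasures.

As long as the algorithm has not failed, (5) shows that evaluating a trial $O_{r+1}$ on all positions costs at most
$$n+\sum_{p\le r}|E_p|\Lambda2^p\le n(1+m\Lambda).$$
The recursion has depth at most $m$. Each level stores a check, a partial sum and a budget counter. Each unit of cost accounts for $\operatorname{poly}(m)$ time.

Thus the algorithm is efficient, and the offsets together with the $m$ chosen partitions form an amortized description. This proves Proposition 11. ∎

## 6. A high-rate list-recoverable code

**Theorem 14.** Fix $\ell,\zeta$. There are $\rho>0$ and $b_0$ such that the following holds for every fixed $b\ge b_0$ and every large $n$. There is an explicit additive code in $(\mathbb F_2^b)^n$ of rate at least $1-\zeta$ and distance greater than $\rho$. Given lists of size $\ell$, an efficient algorithm outputs amortized descriptions of exactly the codewords within distance $\rho$ of the lists. There are $O(1)$ of them.

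*Proof.* First let $n=2^m$. Take $C_1,\rho,L$ from Proposition 5 with $\eta=\min(m^{-600},\eta_0)$. Take $C_2$ from Proposition 6 with input list size $L$ and $\epsilon=\rho/4$. Let
$$C=C_1\cap C_2\cap C_3.$$
Its rate is at least $1-4\zeta-1/m\ge1-5\zeta$. It is explicit by Gaussian elimination.

Proposition 5(b) followed by Proposition 11 is an efficient unique decoder for $C$ with radius $\rho$. Its existence implies that the distance exceeds $\rho$.

Given lists, apply Proposition 5(a), then Proposition 6, and then the unique decoder to each resulting word. Every codeword within distance $\rho$ of the lists is obtained from at least a $\kappa$ fraction of these words. Each word yields at most one codeword, so there are at most $1/\kappa$ such codewords.

Discard descriptions that violate a constraint of $C$, lie too far from the lists, or duplicate an earlier word. Each constraint involves $\operatorname{poly}(m)$ positions, and each position lies in $\operatorname{poly}(m)$ constraints. So these tests evaluate each position of each description only $\operatorname{poly}(m)$ times, and they are efficient.

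For general $n$, choose a power of two $n'\in(\zeta n/2,\zeta n]$. Take the direct product of $\lfloor n/n'\rfloor\le2/\zeta$ copies of the length-$n'$ code, and pad with zeros. The rate is at least $1-6\zeta$ and the distance exceeds $\rho\zeta/2$.

A codeword within distance $\rho\zeta/2$ of the lists is within distance $\rho$ in every factor. Decode the factors and test the constantly many combinations. Renaming $\zeta$ and $\rho$ completes the proof. ∎

## 7. Proof of Theorem 1

### Construction

Put $\xi=\varepsilon/5$, and choose a dyadic rational $R'\in[R+\xi,R+2\xi]$. Choose the remaining constants in the following order.

1. Let $Q$ be a power of two large enough for Lemma 3, and for F4 for all $L\le k$. Put $\ell'=\lceil Q^{2\ell/\xi}\rceil$.
2. Take $\rho,b_0$ from Theorem 14 for list size $\ell'$ and rate $1-\xi$.
3. Take a large $d$ from F5 with $\nu=\rho/(k+1)^{k+1}$, such that $b=R'd\log_2Q\ge b_0$.

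For large enough $d$, Lemma 3 and F4 give a linear code in $\mathbb F_Q^d$ of rate $R'$ that satisfies both conclusions. It has constant size and can be found by exhaustive search. Let $I:\mathbb F_2^b\to\mathbb F_Q^d$ be an additive encoder for it.

Let $C_{\rm out}\subseteq(\mathbb F_2^b)^N$ be the code from Theorem 14. Map each $x\in C_{\rm out}$ to the word $c\in(\mathbb F_Q^d)^N$ defined by
$$(c_{\pi_i(u)})_i=I(x_u)_i\qquad(u\in[N],\ i\in[d]).$$
The image $C$ is explicit and additive, has constant alphabet size, and has rate at least $(1-\xi)R'\ge R$.

### Part (a)

Given $\mathcal S$ and $u\in[N]$, project each list $S_{\pi_i(u)}$ to its $i$-th coordinate. List recover the inner code from these $d$ lists, with radius $1-R'-\xi\ge1-R-3\xi$. This gives a local description of lists of size at most $\ell'$ for $C_{\rm out}$.

Suppose $\Delta(c,\mathcal S)\le1-R-5\xi$. By F5, for all but a $\nu\le\rho$ fraction of $u$, the inner error fraction is at most $1-R-4\xi$. For these $u$, the new list contains $x_u$. Theorem 14 therefore finds an amortized description of $x$, among $O(1)$ descriptions.

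Computing all symbols of $c$ in order evaluates each symbol of $x$ exactly $d$ times. So we can efficiently test the distance of each resulting codeword from $\mathcal S$, and print those within the radius. All exponents in the construction are absolute, which gives $c_0$.

### Part (b)

That this transformation inherits the list-size bound of its inner code was shown in [JMST]. We give a short proof using the partition argument of [AGGLZ]. Write $x_+=\max(x,0)$.

First take $p$ distinct inner codewords, where $2\le p\le k+1$, and any word of length $d$. Let $n_i$ be the number of these codewords that agree with the word at $i$. Then
$$\mathbb E_i(n_i-1)_+\le(p-1)(R+3\xi).\tag{6}$$
Indeed, changing the word where $n_i=0$ so that all $n_i\ge1$ does not decrease the left side. After this change, (6) follows directly from F4.

Now fix a word $y$ of length $N$. Let $A_v$ be the set of codewords of $C$ that agree with $y$ at $v$. For $Z\subseteq C$, put
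$$\omega(Z)=\mathbb E_v(|A_v\cap Z|-1)_+.$$
We claim that
$$\omega(Z)\le(|Z|-1)(R+4\xi)\qquad\text{whenever }1\le|Z|\le k+1.\tag{7}$$

Suppose $Z$ is a minimal counterexample, so $|Z|\ge2$. For a partition $\mathcal P$ of $Z$ into $p\ge2$ parts, let
$$F_{\mathcal P}(v)=(\#\{\text{parts meeting }A_v\}-1)_+.$$
By minimality,
$$\mathbb E_vF_{\mathcal P}(v)=\omega(Z)-\sum_{Y\in\mathcal P}\omega(Y)>(p-1)(R+4\xi).$$

There are at most $(k+1)^{k+1}$ partitions. Apply F5 to each function $F_{\mathcal P}/(p-1)$. For all but a $\rho$ fraction of $u$, every such partition satisfies
$$\mathbb E_iF_{\mathcal P}(\pi_i(u))>(p-1)(R+3\xi).\tag{8}$$

The outer distance exceeds $\rho$. So at one of these $u$, the outer symbols of the members of $Z$ are not all equal. Partition $Z$ according to that symbol. The parts give $p\ge2$ distinct inner codewords. Each part meeting $A_{\pi_i(u)}$ gives an inner codeword whose $i$-th entry is $(y_{\pi_i(u)})_i$. Thus (8) contradicts (6), which proves (7).

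Finally, for $Z=\{c^0,\dots,c^L\}$,
$$\sum_{i=0}^L\Delta(y,c^i)=L+1-\mathbb E_v|A_v\cap Z|\ge L-\omega(Z)\ge L(1-R-4\xi)>L(1-R-\varepsilon).\qquad∎$$
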